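\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\Prob{\mathbb{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\q{\mathbf{q}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Polynomial patterns in the almost primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11B30, 11N25, 11N32}

\begin{abstract}
Let $P_1,\dots,P_k$ be integer polynomials of degree at most $d$, no two of which differ by a constant. We prove the asymptotic formula of Bateman--Horn type for the number of $n\le N$ and $m\le M$ such that each of $n+P_1(m),\dots,n+P_k(m)$ is a product of exactly two primes, throughout the range $N^\eps\le M=o(N^{1/d})$. The formula of Tao and Ziegler for primes requires distinct top degree coefficients and $M$ close to $N^{1/d}$. We need neither condition, but we do not settle the case of primes. One entry may be taken prime, and the smaller factors of the others may be taken barely larger than all powers of $\log N$. In particular, Hypothesis H holds for every such pattern up to prime factors of polylogarithmic size.

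The main step is to show that these almost primes are Gowers uniform in almost all intervals of length $N^\eps$. For this we use the Hoeffding decomposition to amplify one tiny prime factor into a type II structure of polynomial length. The other inputs are the type II inverse theorem of Matom\"aki, Radziwi{\l}{\l}, Shao, Tao and Ter\"av\"ainen, the recent zero-free half-plane for Dirichlet $L$-functions, and the transference theory of Tao and Ziegler.
\end{abstract}

\maketitle

\section{Introduction}

Green and Tao \cite{gt-primes} found arithmetic progressions of every length in the primes. Tao and Ziegler \cite{tz-pattern} did the same for the patterns $n+P_1(m),\dots,n+P_k(m)$, where the $P_i$ are integer polynomials vanishing at the origin. Much more is expected.

Call polynomials $P_1,\dots,P_k\in\Z[m_1,\dots,m_r]$ of degree at most $d$ \emph{non-degenerate} if $P_i-P_j$ is non-constant for all $i\ne j$. Put
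$$\beta_p\coloneqq \E_{n\in\Z/p\Z}\,\E_{\vec m\in(\Z/p\Z)^r}\prod_{i=1}^k\frac{p}{p-1}1_{p\nmid n+P_i(\vec m)},$$
and call the polynomials \emph{admissible} if no $\beta_p$ vanishes. In the non-degenerate case the $P_i(\vec m)$ are distinct modulo $p$ for all but a proportion $O(1/p)$ of the $\vec m$, so $\beta_p=1+O(p^{-2})$. Schinzel's Hypothesis H predicts that an admissible pattern consists of primes infinitely often. The Bateman--Horn heuristic \cite{bateman} refines this to
\begin{equation}\label{bh}
\E_{n\in[N]}\,\E_{\vec m\in[M]^r}\prod_{i=1}^k\Lambda(n+P_i(\vec m))=\prod_p\beta_p+o(1).
\end{equation}
The basic result in this direction is the following.

\begin{theorem}[Tao--Ziegler \cite{tz}]\label{tzthm}
Suppose that $P_i-P_j$ has degree exactly $d$ for all $i\neq j$. Then \eqref{bh} holds if $M/N^{1/d}$ tends to zero sufficiently slowly.
\end{theorem}

Matthiesen, Ter\"av\"ainen and Wang \cite{mtw} have since given a strong error term for $r=1$, under the same hypothesis on the polynomials.

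The two restrictions in Theorem \ref{tzthm} have one cause. If $P_i-P_j$ has degree $e$, then two entries of the pattern lie within $O(M^e)$ of each other, and the method needs Gowers uniformity on intervals of that length. For the primes near $X$ this has been proved in all intervals of length $X^{3/5+\eps}$ \cite{mpptw}, and in almost all intervals of length $X^{1/3+\eps}$ \cite{mrstt}. The general case of \eqref{bh} calls for length $X^\eps$, which has been reached for the Liouville and divisor functions \cite{mrttz}, \cite{mrstt}. We know of no proof of \eqref{bh} for $n,n+m,n+2m,n+m^{10}$, even on the generalized Riemann hypothesis.

This paper does not prove \eqref{bh} either. It shows that both restrictions can be removed once the entries are allowed a second prime factor. Let $\Omega(n)$ count the prime factors of a positive integer $n$ with multiplicity.

\begin{theorem}[Main theorem]\label{main}
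Let $P_1,\dots,P_k\in\Z[m_1,\dots,m_r]$ be non-degenerate and of degree at most $d$. Let $\ell_1,\dots,\ell_k$ be positive integers, at most one of which equals $1$. Fix $\eps>0$, and let $N^\eps\le M=o(N^{1/d})$. Then the number of $(n,\vec m)\in[N]\times[M]^r$ with $\Omega(n+P_i(\vec m))=\ell_i$ for all $i$ is
$$\Big(\prod_p\beta_p+o(1)\Big)NM^r\prod_{i=1}^k\frac{(\log\log N)^{\ell_i-1}}{(\ell_i-1)!\,\log N}.$$
\end{theorem}

The parity of each $\Omega(n+P_i(\vec m))$ is prescribed here, so sieve methods alone do not give the result. It appears to be new already for three-term arithmetic progressions with difference at most $N^\eps$. The closest earlier work on almost primes concerns short intervals \cite{mt} and pairs $n,n+m$ \cite{evans}.

In fact the extra prime factors can be made very small. Let $\Lambda'$ be the restriction of the von Mangoldt function $\Lambda$ to the primes.

\begin{definition}
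A \emph{window} (at scale $N$) is the set $\cQ$ of primes in an interval $(Q,Q']$, where $Q'\ge2Q$ and
$$\frac{\log Q}{\log\log N}\to\infty,\qquad \frac{\log Q'}{\log N}\to0 .$$
It is \emph{short} if $Q'\le4Q$, and \emph{long} if $Q'\ge Q^2$. A \emph{random prime from $\cQ$} takes each value $q\in\cQ$ with probability proportional to $1/q$. Given a tuple $\vec\cQ=(\cQ_1,\dots,\cQ_t)$ of windows, let $\mathbf c$ be a product of independent random primes, one from each window, and set
$$\Lambda_{\vec\cQ}(n)\coloneqq \E\ \mathbf c\,1_{\mathbf c\mid n}\,\Lambda'(n/\mathbf c).$$
For the empty tuple this is $\Lambda'$.
\end{definition}

\begin{theorem}[Small cofactors]\label{weighted}
Let $P_1,\dots,P_k$ and $M$ be as in Theorem \ref{main}. Let $\vec\cQ_1,\dots,\vec\cQ_k$ be tuples of long windows, of fixed lengths, at most one of them empty. Then
$$\E_{n\in[N]}\,\E_{\vec m\in[M]^r}\prod_{i=1}^k\Lambda_{\vec\cQ_i}(n+P_i(\vec m))=\prod_p\beta_p+o(1).$$
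\end{theorem}

\begin{corollary}[Hypothesis H up to polylogarithmic factors]\label{qual}
Let $P_1,\dots,P_k$ be non-degenerate and admissible. Then there is a constant $C$ such that, for infinitely many positive $n,m_1,\dots,m_r$, the number $n+P_1(\vec m)$ is prime and each $n+P_i(\vec m)$ with $i\ge2$ is the product of a prime and a prime $q_i\le\log^Cn$.
\end{corollary}

\begin{proof}
Otherwise there is a slowly growing $C=C(N)\to\infty$ for which no solution has $n>N^{1/2}$. This contradicts Theorem \ref{weighted} with $M=N^{1/(2d)}$ and the window $(Q,Q^2]$, where $Q=\log^{C/3}N$.
\end{proof}

These results rest on the following estimate. Write
$$\rho_z(n)\coloneqq \prod_{p\le z}\frac p{p-1}1_{p\nmid n}.$$

\begin{theorem}[Discorrelation in almost all short intervals]\label{disc}
Fix $\eps>0$, an integer $t\ge1$, a filtered nilmanifold $G/\Gamma$, and a Lipschitz function $F$ on it. Let $\vec\cQ$ be a $t$-tuple of windows at scale $X$. If $X^\eps\le H\le X$ and $\log^2X\le y\le X^{o(1)}$, then
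$$\int_X^{2X}\sup_g\Big|\sum_{x<n\le x+H}(\Lambda_{\vec\cQ}-\rho_y)(n)F(g(n)\Gamma)\Big|\,dx=o(HX),$$
where $g$ ranges over all polynomial sequences in $G$.
\end{theorem}

We now describe the method. The type II estimates of \cite{mrstt}, which build on work of Walsh \cite{walsh}, apply to integers having a factor between $X^c$ and $HX^{-c}$, with $c>0$ fixed. Only a proportion $O(1/\log\log X)$ of the products of two primes have such a factor. Typically the smaller prime has size $\exp(\log^uX)$, with $u$ equidistributed in $(0,1)$. To work directly with so small a prime one would iterate the argument of \cite{mrstt} an unboundedly large number of times, and each iteration is costly.

Suppose instead that $\Lambda_\cQ$ correlates with a function $\psi$ which is a nilsequence on each short interval. As in the criterion of K\'atai \cite{katai} and of Bourgain, Sarnak and Ziegler \cite{bsz}, the dilates $\psi(qn)$ and $\psi(q'n)$ then correlate for many $q,q'\in\cQ$. Because $\psi$ is locally a nilsequence, this correlation survives when $n$ is replaced by its product with very many further random primes from $\cQ$. Thus the function
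$$(q_1,\dots,q_r)\mapsto\psi(q_1\cdots q_r\,\cdot),\qquad Q^r\approx X^\eta,$$
keeps a fixed share of its energy when one coordinate is averaged out. It is symmetric, and this forces it to keep a share $X^{-o(1)}$ when a positive proportion of the coordinates are averaged out. The result is a type II sum with a variable of polynomial size. The bounds in \cite{mrstt} are polynomial, so they tolerate the loss.

Passing to long products of small primes goes back, for Dirichlet polynomials, to Matom\"aki and Radziwi{\l}{\l} \cite{mr}, and long paths of primes occur in \cite{mrttz}. Fixing most coordinates of a symmetric function is a familiar device in direct product testing \cite{dg}.

We also use the zero-free half-plane proved in the recent preprint \cite{qrh}. It enters only through \eqref{pnt} below, and any fixed half-plane $\operatorname{Re}s>1-c$ would serve.

\subsection{Notation}

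We write $[N]=\{n\in\Z:1\le n\le N\}$ and $e(x)=e^{2\pi ix}$. The symbol $\E$ denotes both averages and expectations, and random variables are in boldface. The asymptotic parameter is $N$ or $X$. Implied constants may depend on fixed quantities. Everything else may vary with the asymptotic parameter, so our $o(1)$ terms are uniform in these other quantities.

For nilmanifolds we follow \cite{gt-orbits}. A \emph{nilsequence} is a function $F(g(n)\Gamma)$, with $G/\Gamma$ fixed, $g$ an arbitrary polynomial sequence, and $F$ of Lipschitz norm $O(1)$. As in \cite{mrstt}, $|\sum_{n\in I}f(n)|^*$ is the maximum of $|\sum_{n\in P}f(n)|$ over arithmetic progressions $P\subset I$. The polynomials $P_i$ do not appear in Sections \ref{samp-sec}--\ref{amp-sec}, where the letters $d,m,r$ are reused.

\section{Sampling a nilsequence along multiples}\label{samp-sec}

We first record a standard consequence of the factorization theorem.

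\begin{lemma}[Periodic approximation]\label{periodic}
Let $\phi$ be a nilsequence. There is a constant $C$, depending only on $G/\Gamma$, with the following property. Let $Y$ be large, and let $I$ be an interval with $|I|\ge Y^C$. Then there are an integer $m\le Y^C$, a partition of $I$ into intervals $J$ with $|J|\ge|I|/Y^C$, and $m$-periodic functions $\phi_J$ bounded by $\|F\|_\infty$, such that
$$\Big|\sum_{n\in J}(\phi-\phi_J)(n)\Big|^*\ll |J|/Y .$$
\end{lemma}

\begin{proof}
Let $A$ be a large constant. By \cite[Theorem 1.19]{gt-orbits} there are $Y\le K\ll Y^{O_A(1)}$ and a factorization $g=\epsilon g'\gamma$ on $I$. Here $\epsilon$ is $(K,|I|)$-smooth, $g'$ is totally $K^{-A}$-equidistributed in a $K$-rational subnilmanifold, and $\gamma$ is $K$-rational, with $\gamma(n)\Gamma$ of period $m\le K$.

Cut $I$ into intervals $J$ of length comparable to $|I|/K^2$. Freezing $\epsilon$ on $J$ changes $\phi$ by $O(1/K)$. On each residue class modulo $m$, what remains is a function of Lipschitz norm $K^{O(1)}$, evaluated along a totally $K^{-cA+O(1)}$-equidistributed sequence, where $c>0$ depends only on $G/\Gamma$. (See \cite[\S2 and Appendix B]{gt-mobius}.) On this class let $\phi_J$ be the integral of that function. The sum of $\phi-\phi_J$ over any progression in $J$ is then $O(|J|/K+K^{-cA+O(1)}|I|)$, which suffices for large $A$.
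\end{proof}

\begin{lemma}[Sampling]\label{sample}
Fix $\theta>0$, and fix $\eta>0$ sufficiently small in terms of $\theta$ and $G/\Gamma$. Let $\phi$ be a nilsequence and $I$ an interval with $|I|\ge X^{\theta/2}$. Then there are an integer $m\le X$ and a number $\mu$, with $|\mu|\le\|F\|_\infty$, such that
$$\sum_{n:\,dn\in I}d\,\rho_z(n)\phi(dn)=\Big(\mu+O\Big(e^{-v}+\frac1{\log X}\Big)\Big)|I|$$
whenever $d\le X^\eta$ is coprime to $m$, $v\ge2$, and $\log^2X\le z\le X^{\eta/v}$. For $\phi=1$ one may take $m=\mu=1$.
\end{lemma}

We call $m$ the \emph{period} and $\mu$ the \emph{mean} of $\phi$ on $I$. Neither depends on $d$, $v$ or $z$.

\begin{proof}
Apply Lemma \ref{periodic} with $Y=X^{3\eta}$. For small $\eta$ we have $m\le X$ and $|J|\ge mX^{3\eta}$. By the fundamental lemma of the sieve \cite[Lemma 6.3]{ik}, $\rho_z$ lies between two divisor sums $\sum_{a\mid n}\lambda^\pm_a$, where $\lambda_a^\pm\ll\log X$ is supported on $a\le X^\eta$ and $\sum_a\lambda^\pm_a/a=1+O(e^{-v})$. Replacing $\rho_z$ by the upper sum gives
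$$\sum_{dn\in J}d\,\rho_z(n)(\phi-\phi_J)(dn)\ll e^{-v}|J|+dX^\eta(\log X)\Big(1+\frac{|J|}Y\Big),$$
which is acceptable.

The fundamental lemma also shows that, up to a relative error $O(e^{-v}+1/\log X)$, the weight $d\rho_z(n)1_{dn\in J}$ has mass $|J|$ and is equidistributed among the classes modulo $m$ that are coprime to all primes $p\mid m$ with $p\le z$. The proportion of these classes that are not units is at most $\sum_{p\mid m,\,p>z}1/p\ll1/\log X$. Multiplication by $d$ permutes the units. So the claim holds with
$$\mu\coloneqq \sum_J\frac{|J|}{|I|}\,\E_{a\in(\Z/m\Z)^\times}\phi_J(a).\qedhere$$
\end{proof}

A random prime $\q$ from a short window takes each value with probability $O(Q^{-1}\log Q)$. Since $Q$ exceeds every fixed power of $\log X$, for large $X$ we have
\begin{equation}\label{coprime}
\Prob(\q\mid m)\le Q^{-1/2}\qquad(m\le X).
\end{equation}
In particular a product of $O(\log X)$ such primes is coprime to any given $m\le X$ with probability $1-o(1)$.

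\section{A type II estimate}

We use the following form of the type II inverse theorem of \cite{mrstt}.

\begin{theorem}[Matom\"aki--Radziwi{\l}{\l}--Shao--Tao--Ter\"av\"ainen]\label{inverse}
Fix $\eps>0$, $G/\Gamma$ and $F$, and let $X^\eps\le H\le X^{1-\eps}$. Let $f=\alpha*\beta$, where $|\alpha|,|\beta|\le X^{o(1)}$ and $\beta$ is supported on $[X^\eps,HX^{-\eps}]$. Suppose that
\begin{equation}\label{large}
\int_X^{2X}\sup_g\Big|\sum_{x<n\le x+H}f(n)F(g(n)\Gamma)\Big|^*dx\ge HX^{1-o(1)}.
\end{equation}
Then there is a real $T$ with $|T|\le X^{O(1)}$ such that
\begin{equation}\label{largeT}
\int_X^{2X}\Big|\sum_{x<n\le x+H}f(n)n^{iT}\Big|^*dx\ge HX^{1-o(1)}.
\end{equation}
\end{theorem}

\begin{proof}
This is \cite[Theorem 4.2(ii), (iii)]{mrstt}, together with the induction on $\dim G$ through which it is applied there. We recall how the pieces fit, since it matters that all losses are polynomial.

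The cited theorem allows the complexity of $G/\Gamma$, the Lipschitz norm of $F$, and the coefficients to have size $\delta^{-O(1)}$. We take $\delta=X^{-o(1)}$. Its hypothesis is that, for a set of $x$ of measure at least $\delta X$, the sum in \eqref{large} is at least $\delta H$ for some $g=g_x$. Its conclusions hold on a subset of measure $\delta^{O(1)}X$, and are as follows.
\begin{itemize}
\item If $F(g_x(n)\Gamma)$ is a polynomial phase, there are $|T|\le X^{O(1)}$ and $m\le\delta^{-O(1)}$, independent of $x$, such that $F(g_x(n)\Gamma)n^{-iT}$ has total variation $\delta^{-O(1)}$ on each residue class modulo $m$ in $(x,x+H]$. Summation by parts gives \eqref{largeT}.
\item If $G$ is non-abelian with one-dimensional centre, and $F$ has a non-trivial central frequency, then a non-trivial horizontal character of size $\delta^{-O(1)}$ is $\delta^{-O(1)}$-smooth along $g_x$. One then factors $g_x$ through a proper rational subgroup. Passing to subprogressions and pigeonholing, one recovers the hypothesis in a smaller dimension, with $\delta^{O(1)}$ in place of $\delta$.
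\end{itemize}
In general one expands $F$ into central frequencies and divides by the kernel of the frequency. This either lowers the dimension or leads to one of the two cases. In dimension zero one takes $T=0$.
\end{proof}

\begin{theorem}[Zero-free half-plane \cite{qrh}]
No Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.
\end{theorem}

By Perron's formula it follows that, for every character $\chi$ modulo $m$,
\begin{equation}\label{pnt}
\sum_{p\le x}\chi(p)p^{-it}\log p=1_{\chi=\chi_0}\frac{x^{1-it}}{1-it}+O\big(x^{9/10}\log^2(m(|t|+2))\big).
\end{equation}
For the rest of this section $\cQ$ is a short window at scale $X$, and $\q,\q_1,\q_2,\dots$ are independent random primes from it. Put $B(\chi,t)\coloneqq \E\,\chi(\q)\q^{-it}$. For $m,|t|\le X^{O(1)}$, partial summation in \eqref{pnt} gives
\begin{equation}\label{Bsmall}
|B(\chi,t)|\le Q^{-1/20}\quad\text{unless $\chi$ is principal and }|t|\le Q.
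\end{equation}

\begin{lemma}[Parseval bound]\label{parseval}
Let $f$ be finitely supported with $|f|\le K$, and put $D(t)\coloneqq \sum_nf(n)n^{-1-it}$. If $H\le X$, $2\le U\le X$ and $T\in\R$, then
\begin{multline*}
\frac1{HX}\int_X^{2X}\sup_{J\subset(x,x+H]}\Big|\sum_{n\in J}f(n)n^{iT}\Big|\,dx\\
\ll\frac{KX}{UH}+\Big(\int_\R|D(t-T)|^2\min(1,U^2/t^2)\,dt\Big)^{1/2},
\end{multline*}
where $J$ ranges over intervals.
\end{lemma}

\begin{proof}
Let $S(y)\coloneqq U\sum_{n:\,(1-1/U)n\le y<n}f(n)n^{-1+iT}$. The sum over $J$ equals $\int_JS(y)\,dy+O(KX/U)$. By Cauchy--Schwarz it remains to bound $\int_0^\infty|S(y)|^2\,dy/y$. The Mellin transform $\int_0^\infty S(y)y^{-it}\,dy/y$ is $O(|D(t-T)|\min(1,U/|t|))$, and Plancherel's theorem finishes the proof.
\end{proof}

\begin{proposition}[Type II estimate]\label{typeii}
Fix $0<\gamma<1/10$, $G/\Gamma$ and $F$. Let $H\le X^{1/2}$, and let $j$ satisfy $Q^j\ge X^\gamma$ and $(4Q)^j\le H^{1/4}$. Put $\beta(b)\coloneqq b\,\Prob(\q_1\cdots\q_j=b)$. Let $|\alpha|\le X^{o(1)}$ be supported on integers in $[XH^{-1/3},X]$ with no prime factor up to $X^\gamma$, and assume that
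\begin{equation}\label{low}
\Big|\sum_a\alpha(a)a^{-1-it}\Big|\le X^{-\gamma}\qquad(|t|\le Q).
\end{equation}
Then $f=\alpha*\beta$ is bounded by $X^{o(1)}$, and \eqref{large} fails along every sequence $X\to\infty$.
\end{proposition}

\begin{proof}
Since $\sum_{q\in\cQ}1/q\asymp1/\log Q$ and $j=o(\log X/\log\log X)$, we have
$$\beta(b)\le j!\,O(\log Q)^j\le O(\log X)^j=X^{o(1)}.$$
The divisor bound gives $|f|\le X^{o(1)}$. If \eqref{large} holds, then Theorem \ref{inverse} gives \eqref{largeT} for some $T$.

Put $R\coloneqq X^{\gamma/1000}$. Progressions of step greater than $R$ contribute at most $HX^{1+o(1)}/R$ to \eqref{largeT}. For a class $c$ modulo $m\le R$, we apply Lemma \ref{parseval} to the restriction of $f$ to this class, with $U\coloneqq XH^{-1/2}$. The Dirichlet polynomial is
$$D(t)=\E\sum_a\alpha(a)a^{-1-it}\,\mathbf b^{-it}\,1_{a\mathbf b\equiv c\ (m)},\qquad \mathbf b\coloneqq \q_1\cdots\q_j .$$

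Write $\mathbf b=\mathbf b_0\mathbf b_1$, where $\mathbf b_0$ is the product of those $\q_i$ that divide $m$. Then $a\mathbf b_1$ is a unit modulo $m$. Hence the indicator equals $\sum_\chi c_\chi(\mathbf b_0)\chi(a\mathbf b_1)$, with $|c_\chi|\le1$. Summing over the possible sets $\{i:\q_i\mid m\}$ and using independence, we obtain
$$|D(t)|\le\sum_{\chi\ (m)}|A(\chi,t)|\big(|B(\chi,t)|+\Prob(\q\mid m)\big)^j,$$
where $A(\chi,t)\coloneqq \sum_a\alpha(a)\chi(a)a^{-1-it}$.

The $j$-th power is always at most $1$. By \eqref{coprime} and \eqref{Bsmall} it is at most $X^{-\gamma/30}$ for $|t|\le X^{O(1)}$, unless $\chi$ is principal and $|t|\le Q$. In that case $|A(\chi,t)|\le X^{-\gamma}$ by \eqref{low}. As $\alpha$ is supported above $U$, the mean value theorem for Dirichlet polynomials bounds the integral of $|A(\chi,t)|^2$ over any interval of length $U$ by $X^{o(1)}$. Estimating the range $|t|>X^3$ trivially, we conclude that
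$$\int_\R|D(t-T)|^2\min(1,U^2/t^2)\,dt\ll m^2X^{-\gamma/15+o(1)}\ll X^{-\gamma/20}.$$
There are at most $R^2$ pairs $(c,m)$. So the left side of \eqref{largeT} is at most
$$HX^{1+o(1)}\big(R^{-1}+R^2H^{-1/2}+R^2X^{-\gamma/40}\big),$$
which is a contradiction.
\end{proof}

We also need the case of Theorem \ref{disc} with no nilsequence. Estimates of this kind are familiar from \cite{mt}.

\begin{lemma}\label{plain}
Fix $\theta\in(0,1)$, and partition $(X,2X]$ into intervals $I$ of equal length $H=X^{\theta+o(1)}$. Then $\sum_I|\sum_{n\in I}(\Lambda_\cQ(n)-1)|=o(X)$.
\end{lemma}

\begin{proof}
Let $\alpha\coloneqq (\Lambda'-1)1_{(X/(4Q),\,2X/Q]}$ and $f(n)\coloneqq \E\,\q1_{\q\mid n}\alpha(n/\q)$. Each inner sum is $\sum_{n\in I}f(n)+O(Q)$, and $I\subset(x,x+2H]$ for a set of $x$ of measure $H$. Apply Lemma \ref{parseval} with $2H$ in place of $H$, with $T=0$ and with $U=XH^{-1/2}$.

Here $D(t)=B(1,t)\sum_a\alpha(a)a^{-1-it}$. For $|t|\le Q$ the second factor is $O(X^{-1/20})$ by \eqref{pnt}. For $Q<|t|\le X^3$ we use \eqref{Bsmall} and the mean value theorem, and for larger $t$ the trivial bound. The integral in Lemma \ref{parseval} is therefore $O(Q^{-1/10}\log^2X)+o(1)=o(1)$.
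\end{proof}

\section{Amplifying a small prime factor}\label{amp-sec}

In this section we prove Theorem \ref{disc}. The amplification comes from the following lemma.

\begin{lemma}[Amplification]\label{amp}
Let $\q_1,\dots,\q_r$ be independent and identically distributed on a finite set. Let $V$ be a symmetric function of them, with values in a Hilbert space, such that $\E\|V\|^2\le1$. Write $\E_{[j]}$ for the average over $\q_1,\dots,\q_j$. If $\E\|\E_{[1]}V\|^2\ge\delta$, then
$$\E\|\E_{[j]}V\|^2\ge(\delta/4)^{j+1}\qquad(1\le j\le\delta r/4).$$
\end{lemma}

\begin{proof}
Take the Hoeffding (or Efron--Stein) decomposition $V=\sum_{S\subset[r]}V_S$; see \cite{es}. The $V_S$ are orthogonal, and $\E_{[j]}V$ is the sum of those with $S\cap[j]=\emptyset$. By symmetry $\E\|V_S\|^2$ depends only on $|S|$. Put $w_l\coloneqq \sum_{|S|=r-l}\E\|V_S\|^2$. Then $\sum_lw_l\le1$, and
$$\E\|\E_{[j]}V\|^2=\sum_lw_l\,\frac{l(l-1)\cdots(l-j+1)}{r(r-1)\cdots(r-j+1)}.$$
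The case $j=1$ gives $\sum_{l\ge\delta r/2}w_l\ge\delta/2$. For these $l$, and $j\le\delta r/4$, the fraction is at least $(\delta/4)^j$.
\end{proof}

Fix $0<\theta\le1/3$, and partition $(X,2X]$ into \emph{cells} $I$ of equal length $H=X^{\theta+o(1)}$. Assume $|F|\le1$. A \emph{local nilsequence} is a function $\psi$, vanishing outside $(X,2X]$, which on each cell has the form
$$\psi(n)=c_IF(g_I(n)\Gamma),\qquad|c_I|\le1.$$
Fix $\eta\le\theta/10$ so small that Lemma \ref{sample} applies to both $G/\Gamma$ and $(G/\Gamma)^2$. Let $\mu$ be the step function which on each cell equals the mean of $\psi$ there, and put $\psi_0\coloneqq \psi-\mu$.

The weight $1/n$ varies by a factor $1+O(X^{-1/2})$ on a cell or a dilate of a cell. We may therefore insert it into Lemmas \ref{sample} and \ref{plain}, and we do so without comment.

\begin{proposition}[Small dilates are almost orthogonal]\label{key}
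Let $\q$ be a random prime from a short window $\cQ$. Fix $v\ge2$, and put $z\coloneqq X^{\eta/v}$. Then
$$\sum_n\frac{\rho_z(n)}n\,|\E\,\psi_0(\q n)|^2\ll e^{-v}+o(1),$$
with an implied constant independent of $v$.
\end{proposition}

\begin{proof}
Call the left side $\Sigma$. We work in the Hilbert space with $\|u\|^2\coloneqq \sum_n\rho_z(n)|u(n)|^2/n$. Put $r\coloneqq \lfloor\eta\log X/\log(4Q)\rfloor$, so that $r\to\infty$ and $r=o(\log X)$. For independent copies $\q_1,\dots,\q_r$ of $\q$, define the random vector
$$V(n)\coloneqq \psi_0(\q_1\cdots\q_rn).$$
Always $\q_1\cdots\q_r\le X^\eta$. Lemma \ref{sample} with $\phi=1$ gives $\|V\|\ll1$.

\emph{Step 1: inserting the extra primes.} We claim that
\begin{equation}\label{step1}
\E\|\E_{[1]}V\|^2=\Sigma+O(e^{-v})+o(1).
\end{equation}
For $q,q'\in\cQ$ let $\phi(n)\coloneqq \psi_0(qn)\overline{\psi_0(q'n)}$, and put $\mathbf d\coloneqq \q_2\cdots\q_r$. On expanding both squares, it suffices to show that
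\begin{equation}\label{compare}
\E\sum_n\frac{\rho_z(n)}n\phi(\mathbf dn)=\sum_n\frac{\rho_z(n)}n\phi(n)+O(e^{-v})+o(1).
\end{equation}

The function $\phi$ is supported in $(X/(4Q),2X/Q]$, on $O(X/H)$ disjoint intervals $q^{-1}I\cap q'^{-1}I'$. On each of these it is a nilsequence on $(G/\Gamma)^2$. The intervals of length less than $X^{\theta/2}$ contribute $X^{-\theta/2+o(1)}$ to either side.

On each remaining interval, apply Lemma \ref{sample} with $d=1$ and with $d=\mathbf d$. Both give the same main term, provided that $\mathbf d$ is coprime to the period. By \eqref{coprime} this fails with probability $o(1)$. When it fails we bound $\phi$ by $4$ and use the lemma for the constant function. Summing over the intervals proves \eqref{compare}.

\emph{Step 2: removing the low frequencies.} Put $\lambda\coloneqq 1+X^{-1/4}$. Let $\Pi$ be the orthogonal projection onto the functions that are constant on each block $K=(\lambda^i,\lambda^{i+1}]$. It acts by taking weighted averages, so $|\Pi V|\le2$ and
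$$\|\Pi V\|^2\le2\sum_K\Big|\sum_{n\in K}\frac{\rho_z(n)}nV(n)\Big|.$$
Split the inner sums according to the cell $I$ containing $\q_1\cdots\q_rn$. The $O(X^{1/4})$ cells that are shared between two blocks contribute $o(1)$. By Lemma \ref{sample} and the definition of $\psi_0$, any other cell contributes $O((e^{-v}+o(1))H/X)$ if $\q_1\cdots\q_r$ is coprime to its period, and $O(H/X)$ otherwise. Hence
\begin{equation}\label{step2}
\E\|\Pi V\|^2\ll e^{-v}+o(1).
\end{equation}
Let $V'\coloneqq V-\Pi V$. By \eqref{step1} and \eqref{step2}, it is enough to prove that $\E\|\E_{[1]}V'\|^2=o(1)$.

\emph{Step 3: amplification.} Suppose this fails. Along a subsequence, a constant multiple of $V'$ satisfies the hypotheses of Lemma \ref{amp} with a fixed $\delta>0$. Put $j\coloneqq \lfloor\delta r/4\rfloor$. Then
$$Q^j=X^{\delta\eta/4+o(1)},\qquad(\delta/4)^{j+1}=X^{-o(1)}.$$
So there is a value $d\le X^\eta$ of $\q_{j+1}\cdots\q_r$ for which $u\coloneqq \E_{[j]}V'$ has $\|u\|^2\ge X^{-o(1)}$.

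Set $\alpha\coloneqq \rho_z\overline u$ and $f\coloneqq \alpha*\beta$, with $\beta$ as in Proposition \ref{typeii}. Since $u=(1-\Pi)\E_{[j]}V$, we have
\begin{equation}\label{corr}
\sum_n\frac{f(n)}n\psi_0(dn)=\langle\E_{[j]}V,u\rangle=\|u\|^2\ge X^{-o(1)}.
\end{equation}

We check the hypotheses of Proposition \ref{typeii} at $X'\coloneqq X/d$ and $H'\coloneqq 2H/d$, for a small fixed $\gamma$. We have $H'\le X'^{1/2}$ and $(4Q)^j\le X^\eta\le H'^{1/4}$. Since $|u|\le4$, we have $\alpha\ll\log X$. The support of $\alpha$ lies in $[X'/(2(4Q)^j),4X'/Q^j]$ and consists of integers with no prime factor up to $z$. Finally $\Pi u=0$, so $\sum_{a\in K}\alpha(a)/a=0$ for every block $K$. Hence
$$\sum_a\alpha(a)a^{-1-it}\ll|t|X^{-1/4}\log^2X,$$
which gives \eqref{low}.

On the other hand, each dilated cell $d^{-1}I$ lies in $(x,x+H']$ for a set of $x$ of measure $H'/2$. On this cell $\psi_0(dn)$ is a bounded linear combination of $F(g_I(dn)\Gamma)$ and $1$. Thus \eqref{corr} implies \eqref{large} at $X',H'$, either for $F$ or for the constant function. This contradicts Proposition \ref{typeii}.
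\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}]
Take $\theta\coloneqq \min(\eps/2,1/3)$. Each interval in the theorem is a union of cells from $(X,2X]$ and $(2X,4X]$, apart from a negligible remainder. Choosing the $c_I$ and $g_I$ suitably, we see that it suffices to prove
\begin{equation}\label{goal}
\sum_n\frac{(\Lambda_{\vec\cQ}-\rho_y)(n)}n\psi(n)=o(1)
\end{equation}
for every local nilsequence $\psi$. Every window is a disjoint union of short ones, so by convexity we may take all windows short. Lemma \ref{sample}, with $d=1$ and $z=y$, gives
\begin{equation}\label{model}
\sum_n\frac{\rho_y(n)\psi(n)}n=\sum_n\frac{\mu(n)}n+o(1).
\end{equation}

First let $t=1$. By Lemma \ref{plain}, $\sum_n\Lambda_\cQ(n)\mu(n)/n$ also equals the right side of \eqref{model}. It remains to bound
$$\sum_n\frac{\Lambda_\cQ(n)\psi_0(n)}n=\sum_n\frac{\Lambda'(n)}n\,\E\,\psi_0(\q n).$$
On the right $n\asymp X/Q$, and there $\Lambda'(n)\ll v\rho_z(n)$ for $z=X^{\eta/v}$. By Cauchy--Schwarz and Proposition \ref{key}, the square of this sum is $O(ve^{-v})+o(1)$. Since $v$ is arbitrary, \eqref{goal} follows.

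For $t\ge2$, condition on the product $\mathbf d=X^{o(1)}$ of the last $t-1$ random primes. Apply the case $t=1$ to the local nilsequence $\psi(\mathbf d\,\cdot)$ at scale $X/\mathbf d$. This gives
$$\sum_n\frac{\Lambda_{\vec\cQ}(n)\psi(n)}n=\E\sum_n\frac{\rho_y(n)\psi(\mathbf dn)}n+o(1).$$
By Lemma \ref{sample} and \eqref{coprime}, this again equals the right side of \eqref{model}.
\end{proof}

\section{Local Gowers uniformity of the $W$-tricked weights}\label{gowers-sec}

We return to the setting of Theorem \ref{weighted}. A long window is a disjoint union of windows with $Q^2\le Q'\le Q^4$, so by convexity we may assume that all windows are of this kind. Each then has $\sum_{q\in\cQ}1/q\asymp1$. Let $\mathcal E$ be the union of all the windows that occur.

Fix a sufficiently small $\kappa>0$. Let $w$ tend to infinity sufficiently slowly, and put
$$W\coloneqq \prod_{p\le w}p,\qquad N_0\coloneqq \lfloor N/W\rfloor,\qquad M_0\coloneqq \lfloor M/W\rfloor,\qquad R\coloneqq N_0^\kappa .$$
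We identify $[N_0]$ with $\Z/N_0\Z$. For $b\in[W]$ coprime to $W$, define
\begin{align*}
f_{i,b}(x)&\coloneqq \frac{\varphi(W)}W\Lambda_{\vec\cQ_i}(Wx+b)\,1_{x\ge N^{1/2}},\\
\nu_b(x)&\coloneqq \frac{\varphi(W)}W\log R\prod_{p\in\mathcal E}\Big(1-\frac1p\Big)\Bigg(\sum_{\substack{a\mid Wx+b\\ p\mid a\Rightarrow p\notin\mathcal E}}\mu(a)\chi\Big(\frac{\log a}{\log R}\Big)\Bigg)^2.
\end{align*}
From now on $\mu$ is the M\"obius function, and $\chi$ is a fixed smooth even function supported on $[-1,1]$, with $\chi(0)>0$ and $\int_0^1\chi'(t)^2\,dt=1$.

Thus $\nu_b$ is the majorant of \cite{tz}, except that it does not sift by the primes in $\mathcal E$. On the support of $f_{i,b}$ only the term $a=1$ survives, so
\begin{equation}\label{dom}
0\le f_{i,b}\ll\nu_b .
\end{equation}
We check in Appendix \ref{app} that the $\nu_b$ still obey the polynomial forms condition.

Let $\|\cdot\|_{U^s[H]}$ be the usual normalized Gowers norm on $[H]$. For a real function $f$ on $\Z/N_0\Z$, the local norm of \cite{tz} is given by
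$$\|f\|_{U^s_{q[H]}}^{2^s}\coloneqq \E_x\,\E_{\vec h,\vec h'\in[H]^s}\prod_{\omega\in\{0,1\}^s}f\big(x+q\,\omega\cdot(\vec h-\vec h')\big).$$

\begin{proposition}[Local Gowers uniformity]\label{gowers}
Fix $s\ge2$, and suppose that $\vec\cQ_i$ is non-empty. Then $\|f_{i,b}-1\|_{U^s_{q[H]}}=o(1)$ for all integers $1\le q\le W^{O(1)}$ and $N^{\eps/2}\le H\le M_0/q$.
\end{proposition}

\begin{proof}
Write $f=f_{i,b}$ and $\nu=\nu_b$. Put $H'\coloneqq (2s+3)H$ and $\|u\|_{x,s}\coloneqq \|u(x+q\,\cdot)\|_{U^s[H']}$.

In the definition of the local norm, replace $x$ by $x+qn$, where $n$ carries a Fej\'er weight of width $H$ centred in $[H']$. All vertices of the cube then lie in $x+q[H']$. The Fej\'er weights on $n$ and on the $h_l-h'_l$ are averages of linear phases, which do not affect the $U^s$ norm. So the Gowers--Cauchy--Schwarz inequality gives
$$\|f-1\|_{U^s_{q[H]}}^{2^s}\ll\E_x\|f-1\|_{x,s}^{2^s}.$$
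Theorem \ref{forms}, applied on small boxes, gives $\E_x\|\nu-1\|_{x,2s}^{2^{2s}}=o(1)$. By \eqref{dom} we have $\|f-1\|_{x,s}\ll1+\|\nu-1\|_{x,2s}$. It therefore suffices to show that $\|f-1\|_{x,s}=o(1)$ for all but $o(N_0)$ values of $x$. As $qH'=o(N_0)$, we may ignore wraparound.

Put $y\coloneqq \log^2N$ and $f^\sharp(x)\coloneqq \frac{\varphi(W)}W\rho_y(Wx+b)$. By the fundamental lemma, the average in $x$ of $\prod_\omega f^\sharp(x+q\,\omega\cdot\vec h)$, over any set of vertices $\omega\in\{0,1\}^{2s}$, is
$$(1+o(1))\prod_{w<p\le y,\ p\mid q\Delta}(1+O(1/p)),$$
where $\Delta$ is the product of the differences $(\omega-\omega')\cdot\vec h$. The integer $q$ has $O(w/\log w)$ prime factors above $w$, and each $p\le y$ divides $\Delta$ for a proportion $O(1/p)$ of the $\vec h$. So this expression is $1+o(1)$ in mean. It follows that $\|f^\sharp-1\|_{x,2s}=o(1)$ for almost all $x$.

Now suppose that $\|f-f^\sharp\|_{x,s}\ge\delta$ for $\delta N_0$ values of $x$, with $\delta>0$ fixed. We use the inverse theorem of Green, Tao and Ziegler \cite{gtz}, in the relative form of \cite[Theorem 5.1]{dk}. It states that if $|u|\le\tilde\nu$ on $[H']$, if $\|u\|_{U^s[H']}\ge\delta'$, and if $\|\tilde\nu-1\|_{U^{2s}[H']}$ is small enough in terms of $s$ and $\delta'$, then $u$ has correlation $\gg_{s,\delta'}1$ with a nilsequence of complexity $O_{s,\delta'}(1)$. Apply it with $\tilde\nu=(\nu+f^\sharp)/2$. By compactness and pigeonholing there are fixed $G/\Gamma$ and $F$ such that
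$$\Big|\sum_{n\in[H']}(f-f^\sharp)(x+qn)F(g_x(n)\Gamma)\Big|\gg H'$$
for $\gg N_0$ values of $x\asymp N_0$.

Change to the variable $n'=W(x+qn)+b$. The sequence $g_x$ extends to a polynomial sequence in $n'$, and the class of $n'$ modulo $Wq$ can be detected by linear phases. Thus $\Lambda_{\vec\cQ_i}-\rho_y$ has correlation $\gg W^{-O(1)}$ with a nilsequence on $G/\Gamma\times\R/\Z$, on a proportion $\gg1/W$ of the intervals of length $WqH'$ at some height $X\asymp N$. If $w$ grows slowly enough, this contradicts Theorem \ref{disc}. Only countably many conditions on the growth of $w$ arise here, so a diagonal argument meets them all.
\end{proof}

\begin{theorem}[Transference, after Tao and Ziegler]\label{transfer}
There is $s=s(k,d,r)\ge2$ such that the following holds for small $\kappa$. Let $R_1,\dots,R_k\in\Z[m_1,\dots,m_r]$ be non-degenerate, of degree at most $d$, with coefficients $O(W^d)$. Let $0\le f_1\ll\nu_{b_1}$, and let $|f_i|\ll\nu_{b_i}+1$ for $i\ge2$. Suppose that $\|f_1-1\|_{U^s_{q[H]}}=o(1)$ for all $q,H$ as in Proposition \ref{gowers}. Then
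$$\E_{x\in\Z/N_0\Z}\,\E_{\vec m\in[M_0]^r}(f_1-1)(x+R_1(\vec m))\prod_{i=2}^kf_i(x+R_i(\vec m))=o(1).$$
\end{theorem}

\begin{proof}
We use three results of \cite{tz}, with $d_0=1$. Their proofs involve the functions and majorants only through the pointwise bounds and the polynomial forms condition, so they apply to our $\nu_b$.

The generalized von Neumann theorem \cite[Theorem 4.4]{tz} bounds the average by $O(\|f_1-1\|^c)+o(1)$, where $c>0$ and $\|\cdot\|$ is an averaged box norm with polynomial steps. By \cite[Corollary 3.8]{tz} there is a bounded function $f'$ such that $f_1-f'$ is $o(1)$ both in this norm and in the relevant local norms $U^s_{q[H]}$. Hence the bounded function $f'-1$ is $o(1)$ in these local norms. The concatenation estimate \cite[Theorem 2.5]{tz} then gives $\|f'-1\|=o(1)$. The triangle inequality completes the proof.
\end{proof}

\section{The $W$-trick}

Error terms will be handled by a sieve bound. The $\vec m\in[M]^r$ for which two of the $P_i(\vec m)$ coincide form a proportion $O(1/M)$. We discard them throughout.

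\begin{lemma}[Sieve bound]\label{sieve}
Fix $L$, and fix $c>0$ sufficiently small in terms of $L$. Let $I$ be an interval with $|I|\ge N^{1/2}$. Let $c_1,\dots,c_k$ be positive integers whose product has at most $L$ prime factors, counted with multiplicity, all at most $N^c$. Then there are
$$\ll\frac{|I|M^r}{\operatorname{lcm}(c_1,\dots,c_k)\log^kN}$$
pairs $(n,\vec m)\in I\times[M]^r$ such that each $n+P_i(\vec m)$ is $c_i$ times an integer with no prime factor up to $N^c$. The bound is uniform in the constant terms of the $P_i$, provided that these are $O(N)$.
\end{lemma}

\begin{proof}
Fix $\vec m$, and let $\Delta\coloneqq \prod_{i<j}(P_i(\vec m)-P_j(\vec m))$. The integer $n$ lies in one class modulo $\operatorname{lcm}(c_1,\dots,c_k)\le N^{1/4}$. It avoids $k$ classes modulo each prime $p\le N^c$ not dividing $\Delta c_1\cdots c_k$. An upper bound sieve gives the desired count of $n$, up to a factor $\prod_{p\mid\Delta}(1+C/p)$.

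The primes above $\log N$ change this factor by $O(1)$. Expand the rest of the product, and group the terms by their largest prime $p$. This prime divides $\Delta$ for a proportion $O(1/p)$ of the $\vec m$. So the mean of the factor is $O(1+\sum_pp^{-2}\log^Cp)=O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
We keep the notation of Section \ref{gowers-sec}. Split $(n,\vec m)$ into classes modulo $W$. Positive entries below $2WN^{1/2}$ make a negligible contribution. Apart from these, a class contributes only if all entries are coprime to $W$. By the Chinese remainder theorem such classes form a proportion $(\varphi(W)/W)^k\prod_{p\le w}\beta_p$.

On such a class the entries are $W(x+R_i(\vec m'))+b_i$, with $R_i$ as in Theorem \ref{transfer}. Up to negligible errors, $x$ ranges over $[N_0]$ and $\vec m'$ over $[M_0]^r$. Since $M=o(N^{1/d})$, only $o(N_0)$ values of $x$ are affected by passing to $\Z/N_0\Z$. By Lemma \ref{sieve} and the bound $\sum_{p\in\mathcal E}1/p\ll1$, these contribute $o(1)$ in total, with or without wraparound. It thus suffices to show that
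$$\E_{x\in\Z/N_0\Z}\,\E_{\vec m'\in[M_0]^r}\prod_{i=1}^kf_{i,b_i}(x+R_i(\vec m'))=1+o(1).$$
By \eqref{dom}, Proposition \ref{gowers} and Theorem \ref{transfer}, the factors with $\vec\cQ_i$ non-empty can be replaced by $1$, one after another. At most one factor remains. Its mean is $1+o(1)$, by the prime number theorem in arithmetic progressions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $L\coloneqq \sum_i(\ell_i-1)$. If $L=0$ then $k=1$, and the claim follows from the prime number theorem. So let $L\ge1$. Take the long window $\cQ$ with $Q=\exp((\log\log N)^2)$ and $Q'=N^{1/\log\log N}$. Then
$$\mathcal L\coloneqq \sum_{q\in\cQ}\frac1q=(1+o(1))\log\log N,\qquad\sum_{p\le N,\ p\notin\cQ}\frac1p\ll\log\log\log N.$$
Let $\vec\cQ_i$ consist of $\ell_i-1$ copies of $\cQ$. We may discard the pairs $(n,\vec m)$ having a positive entry below $N/\log^{k+1}N$.

Consider a remaining pair with $\Omega(n+P_i(\vec m))=\ell_i$ for all $i$. Let $c_i$ be the part of $n+P_i(\vec m)$ composed of primes up to $N^c$. For small $c$ we have $\Omega(c_i)\le\ell_i-1$. Call the pair \emph{typical} if $c_1\cdots c_k$ is a product of $L$ distinct primes from $\cQ$. Otherwise $c_1\cdots c_k$ has fewer than $L$ distinct prime factors, or has one outside $\cQ$. Each set of primes arises from $O(1)$ tuples $(c_i)$. So by Lemma \ref{sieve} the number of atypical pairs is
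$$\ll\frac{NM^r(\log\log N)^{L-1}\log\log\log N}{\log^kN}.$$

The weight $\mathcal L^L\prod_i\Lambda_{\vec\cQ_i}(n+P_i(\vec m))$ is supported on the pairs being counted, and is $O(\log^kN)$. On typical pairs it equals $(1+o(1))\log^kN\prod_i(\ell_i-1)!$. The result now follows from Theorem \ref{weighted}.
\end{proof}

\begin{remark}
The number of prime entries mattered only in the last line of the proof of Theorem \ref{weighted}. The argument removes the almost prime entries from any non-degenerate pattern, and leaves the count of the prime entries with $n,\vec m$ in residue classes modulo $W$. So more prime entries can be allowed whenever that count is known, as it is under the hypotheses of Theorem \ref{tzthm}.
\end{remark}

\appendix

\section{The polynomial forms condition}\label{app}

\begin{theorem}\label{forms}
Fix $j$, and let $R_1,\dots,R_j$ be non-degenerate polynomials of bounded degree in boundedly many variables, whose non-constant coefficients have size $W^{O(1)}$. Let $\kappa$ be sufficiently small, and let $\vec h$ range over a box with side lengths between $N^{\eps/4}$ and $N_0$. Then, for all $b_1,\dots,b_j\in[W]$ coprime to $W$,
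$$\E_{x\in\Z/N_0\Z}\,\E_{\vec h}\prod_{l=1}^j\nu_{b_l}(x+R_l(\vec h))=1+o(1).$$
\end{theorem}

\begin{proof}
For $\mathcal E=\emptyset$ this is \cite[Theorem A.1]{tz}, which rests on \cite{tz-pattern} and \cite{tz-narrow}. We recall the computation in order to see the effect of $\mathcal E$.

For fixed $\vec h$, split the range of $x$ into $O(1)$ intervals, on each of which the divisor sums are evaluated at integers $Wx+a_l$. Let $\Delta\coloneqq \prod_{l<l'}(a_l-a_{l'})$. The divisor bound disposes of intervals shorter than $N^{1/2}$ and of the cases with $\Delta=0$. Write $e^t\chi(t)=\int\Phi(\xi)e^{-i\xi t}\,d\xi$, with $\Phi$ rapidly decreasing. Put $z_l\coloneqq (1+i\xi_l)/\log R$ and $z_l'\coloneqq (1+i\xi'_l)/\log R$. Up to a negligible error, the average over an interval is
$$\Big(\frac{\varphi(W)}W\log R\Big)^j\int\prod_{p>w}E_p\ \prod_{l=1}^j\Phi(\xi_l)\Phi(\xi'_l)\,d\xi_l\,d\xi'_l.$$
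When $\mathcal E=\emptyset$ the Euler factors are
$$E_p=\E_{x\in\Z/p\Z}\prod_{l=1}^j\Big(1-1_{p\mid Wx+a_l}\big(p^{-z_l}+p^{-z'_l}-p^{-z_l-z'_l}\big)\Big).$$
Let $\Xi\coloneqq 1+\max_l(|\xi_l|+|\xi_l'|)$. The region $\Xi>\log^{1/2}R$ is negligible. Elsewhere the Euler product, with its normalization, equals
$$(1+o(1))\exp\Big(O\Big(\sum_{p\mid\Delta,\ p>w}\frac1p\Big)\Big)\prod_{l=1}^j\frac{(1+i\xi_l)(1+i\xi'_l)}{2+i\xi_l+i\xi'_l}.$$
The exponential is $1+o(1)$ in mean over $\vec h$. The last product integrates to $1$, by the normalization of $\chi$.

For our majorant, the only change is that $E_p$ is replaced by $(1-1/p)^j$ for $p\in\mathcal E$. For such $p$ the original factor is
$$\Big(1-\frac1p\Big)^j\Big(1+O\Big(\frac1p\min\Big(1,\frac{\Xi\log p}{\log R}\Big)+\frac1{p^2}+\frac{1_{p\mid\Delta}}p\Big)\Big).$$
Recall that $\sum_{p\in\mathcal E}1/p\ll1$, and that $\log^2N\le p\le N^{o(1)}$ for $p\in\mathcal E$. Hence the integrand is multiplied by a bounded factor, which is $1+o(1)$ uniformly for bounded $\Xi$. As $\Phi$ decreases rapidly, the average changes by $o(1)$.
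\end{proof}

\end{document}
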